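# STABLE MIXING OF LINEAR AUTOMORPHISMS OF THE TORUS WITH CENTER OF ANY DIMENSION

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $A$ be a pseudo-Anosov automorphism of $\mathbb T^N$ such that no product of three eigenvalues of modulus one equals $1$. We prove that every volume preserving diffeomorphism $C^r$-close to $A$ mixes at a stretched exponential rate and satisfies the central limit theorem. The center may have any dimension. In particular, the automorphisms given by Salem numbers are stably ergodic.

## 1. Introduction

A matrix $A\in GL(N,\mathbb Z)$ acts on $\mathbb T^N$ preserving volume. It is ergodic exactly when no eigenvalue is a root of unity. In that case it is also Bernoulli [K] and exponentially mixing [L]. Hirsch, Pugh and Shub [HPS] asked the first of the following questions, and the second is its quantitative form.

**Question 1.** *Are all small volume preserving perturbations of an ergodic automorphism ergodic?*

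**Question 2.** *Do they keep a fast decay of correlations and the limit theorems of the linear map?*

Let $E^c$ be the sum of the generalized eigenspaces with eigenvalues of modulus one. For $E^c=0$ both answers are classical. Call $A$ *pseudo-Anosov* if $N\ge2$ and all positive powers of $A$ have irreducible characteristic polynomial. Rodriguez Hertz [RH] answered Question 1 for pseudo-Anosov automorphisms with $\dim E^c=2$. Argentieri and Ulliana [AU] removed the algebraic hypothesis, still with $\dim E^c=2$. The first case left open in [AU] is that of the Salem numbers of degree six.

Stronger properties are known under extra assumptions on the perturbation. Avila and Viana [AV] proved the Bernoulli property for symplectic perturbations on $\mathbb T^4$. Carrasco, Obata, Saghin and Yang [COSY] obtain exponential mixing, up to a period, for certain two dimensional centers that expand on average.

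We answer both questions for a class of automorphisms with centers of every even dimension. Say that $A$ is *non-resonant* if $\lambda_1\lambda_2\lambda_3\ne1$ for any three eigenvalues of modulus one, repetitions allowed.

**Theorem 1.1.** *Let $A$ be pseudo-Anosov and non-resonant. There are $r<\infty$ and a $C^r$ neighborhood $\mathcal U$ of $A$ with the following property. For every volume preserving $f\in\mathcal U$ there is $b>0$ such that, for all $\alpha\in(0,1]$, all $\psi,\psi'\in C^\alpha$ and all $n\ge0$,*
$$\Big|\int(\psi\circ f^n)\,\psi'-\int\psi\int\psi'\Big|\le C_{f,\alpha}\,e^{-n^b}\|\psi\|_{C^\alpha}\|\psi'\|_{C^\alpha}.$$
*In particular, $A$ is stably ergodic.*

**Theorem 1.2.** *Every such $f$ is mixing of all orders, at a stretched exponential rate in the smallest time gap for Hölder observables. Birkhoff sums of Hölder functions satisfy the central limit theorem and the weak invariance principle, possibly with zero variance.*

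**Corollary 1.3.** *These conclusions hold for every pseudo-Anosov automorphism with $\dim E^c\le4$ or $\dim E^c=N-2$. They therefore hold for the companion matrix of every Salem number, and for every pseudo-Anosov automorphism with $N\le9$.*

*Proof.* Suppose $\lambda_1\lambda_2\lambda_3=1$. No two of the factors are inverse to each other, and they are not all equal. If $\dim E^c\le4$, it follows that an eigenvalue is Galois conjugate to its square. This is impossible, because the spectral radius exceeds $1$.

If $\dim E^c=N-2$, apply a Galois automorphism sending $\lambda_1$ to the expanding eigenvalue. Another factor must go to its inverse, again a contradiction. Finally, an irreducible $A$ in odd dimension $N\geq3$ is Anosov. $\square$

Reducible and resonant automorphisms are not covered. The exponent $b$ depends on $f$, and we do not optimize $r=r(A)$.

The proof does not analyze accessibility classes and uses no KAM theorem. In Section 3 we use the rotation in $E^c$ to produce holonomies close to arbitrarily small translations. In Section 4 we split off a linear factor of $f$. In Section 5 we show that, along the fibers of this factor, the holonomies preserve no measure on cotangent directions. By duality, no lifted orbit can then be statistically typical for both strong foliations (Section 6). This destroys the high frequencies along the fibers (Section 7). The remaining frequencies evolve almost linearly and are treated arithmetically (Section 8).

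Several ideas are borrowed. Section 3 is in the spirit of Ghys's iteration for groups close to the identity [Gh]. Section 5 extends the argument with conformal structures in [AV]. The thin boxes of Section 6 are relatives of the juliennes of [PS, BW]. Section 7 plays the role of the high frequency estimates of [D, T, DD].

## 2. Preliminaries

Assume $d=\dim E^c>0$. Write $x=x^s+x^c+x^u$ according to $\mathbb R^N=E^s\oplus E^c\oplus E^u$. Choose an adapted Euclidean norm for which $A|E^c$ is an isometry. By irreducibility the eigenvalues are simple, and every nonzero invariant subspace is dense in $\mathbb T^N$.

After a translation we have $f(0)=0$. We also write $f$ for the lift fixing $0$, and $E^\sigma_f$, $W^\sigma$ for its invariant bundles and leaves. We use the following facts from [RH, Section 2 and Appendix B] and [PSW, ASV].

1. There are Hölder maps $h^\sigma:\mathbb R^N\to E^\sigma$, $\sigma=s,u$, with $h^\sigma f=Ah^\sigma$ and $h^\sigma(x)-x^\sigma$ periodic. The fibers of $(h^s,h^u)$ are the center leaves. They are graphs over $E^c$, and we use $x^c$ as a coordinate on them.
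2. On each unstable leaf, $h^s$ is constant and $h^u$ is a homeomorphism onto $E^u$. The symmetric statement holds for stable leaves.
3. Strong holonomies of bounded length between center leaves are $C^{r-2}$-close to the identity when $f$ is $C^r$-close to $A$. Their derivatives are the usual linear holonomies of $Df|E^c_f$, and are Hölder in all variables.

For $z\in E^u$, let $\varphi^u_z(x)$ be the point of $W^u(x)$ where $h^u=h^u(x)+z$. Define $\varphi^s_y$ likewise. These are actions of $E^u$ and $E^s$ on $\mathbb R^N$ and on $\mathbb T^N$. They permute the center leaves and satisfy $f\varphi^\sigma_zf^{-1}=\varphi^\sigma_{Az}$.

A *leg* is a map $\varphi^\sigma_z$ with $|z|\le1$, and a *word* is a composition of legs. The *size* of a word on a center ball is the maximum of its number of legs and of the first two center derivatives of its partial compositions and their inverses.

A word is *closed* if its parameters add up to zero. A closed word preserves every center leaf in $\mathbb R^N$. It is a product of conjugates of commutators $c(y,z)=[\varphi^s_y,\varphi^u_z]$, with $y,z$ as small as we wish.

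Put $A_0=Df(0)|E^c_f$. We fix a small $\gamma=\gamma(N)>0$, and $O(\gamma)$ denotes a multiple of $\gamma$ depending only on $N$. Up to Lemma 3.2, the constants $C$ depend only on $A$. Afterwards $C$, $c>0$ and the Hölder exponents $\theta$ may depend on $f$. The constants in $O(\varepsilon)$ always depend only on $A$.

## 3. Holonomies

**Lemma 3.1.** *There are $r$ and $q\in(0,4^{-1/\gamma})$ with the following property, where $\delta_k=q^k$. Given a small $\varepsilon>0$, if $f$ is $C^r$-close enough to $A$, there are words $w_{k,i}$, $k\ge0$, $1\le i\le d$, preserving $W^c(0)\subset\mathbb T^N$, such that on $B_k=B(0,\delta_k^\gamma/C)$*
$$w_{k,i}=\mathrm{id}+\varepsilon\delta_kX_{k,i},\qquad\|X_{k,i}\|_{C^{10}}\le C\delta_k^{-\gamma},\qquad\|(X_{k,1},\dots,X_{k,d})^{-1}\|\le C\delta_k^{-\gamma}.$$
*Their sizes on $B_k$ grow at most exponentially in $k$.*

*Proof.* Put $\gamma_0=\gamma/20$. The projection of $\mathbb Z^N$ to $E^c$ is dense, and $\mathbb Z[A]n$ has finite index for $n\neq0$. So $\mathbb Z[A|E^c]$ is dense in $\mathbb R[A|E^c]\simeq\mathbb C^{d/2}$. Choose $p_0\in\mathbb Z[t]$ with $2^{-1-\gamma_0}<|p_0(\lambda)|<2^{-1+\gamma_0}$ at all center eigenvalues. Choose $a$ with $\|p_0\|_{\ell^1}\le2^{a-1}$ and an integer $D\ge\max(10,(a+1)/\gamma_0)$. Set $r=D+4$.

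Push-forward by $A$ acts diagonalizably on polynomial vector fields of degree at most $D$ on $E^c$. Its eigenvalues are algebraic integers of modulus one. Let $p_1$ be the product of the minimal polynomials of those that are not eigenvalues of $A$. It vanishes at no eigenvalue of $A$. Put $Q=p_1p_0^l=\sum Q_jt^j$ and $q=2^{-l}$, with $l$ large. Then:

- $\|Q\|_{\ell^1}\le q^{-a}$;
- $Q(A_*)$ has norm at most $C_Dq^{1-2\gamma_0}$ on these fields;
- $Q(A|E^c)$ has conorm at least $q^{1+2\gamma_0}$.

Choose $n_i\in\mathbb Z^N$ such that the vectors $n_i^c/\varepsilon$ are almost orthonormal. The word $w_{0,i}=\varphi^s_{-n_i^s}\varphi^u_{-n_i^u}$ preserves $W^c(0)\subset\mathbb T^N$, and is as close as we wish to the translation by $n_i^c$. Define
$$w_{k+1,i}=\prod_j\big(f^jw_{k,i}f^{-j}\big)^{Q_j}.$$
Let $e_k$ be the largest $C^{D+1}$ distance from the $w_{k,i}$ to the identity, after $B(0,\delta_k^{\gamma_0})$ is rescaled to the unit ball. Let $\kappa$ be the $C^{D+2}$ distance from $f|W^c(0)$ to $A|E^c$.

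On half of the rescaled ball, $w_{k+1,i}-\mathrm{id}$ has $C^{D+1}$ norm at most $C_Dq^{-a}e_k$. It differs from $Q(A_*)(w_{k,i}-\mathrm{id})$ by at most $C_Q(e_k+\kappa)e_k$ in $C^D$. The next rescaling multiplies derivatives of order $j$ by $q^{\gamma_0(j-1)}$. Taylor's formula gives
$$e_{k+1}\le C_D\big(q^{1-3\gamma_0}+q^{\gamma_0D-a}\big)e_k+C_Q(e_k+\kappa)e_k\le q^{1-4\gamma_0}e_k,$$
if we take first $l$ large and then $\varepsilon,\kappa$ small. Hence $e_k\le C\varepsilon\delta_k^{1-4\gamma_0}$.

The matrix $v_k$ with columns $w_{k,i}(0)$ satisfies $v_{k+1}=Q(A_0)v_k+O(e_k^2)$. By induction its conorm is at least $\frac12\varepsilon\delta_k^{1+4\gamma_0}$. These two estimates give the stated bounds.

Each step multiplies the number of legs by a bounded factor. The new partial compositions are old ones composed with maps whose derivatives are bounded. This bounds the sizes. $\square$

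An *approach* from $x$ to $y$ with *derivative* $g$ is a sequence of words $u_k$ for which there is $K$ such that:

- $u_k$ maps the center ball $B(x,\delta_k^\gamma/K)$ into $W^c(y)$, with size at most $K^{k+1}$;
- on that ball, the first ten derivatives of $u_k$ and of its inverse are bounded by $K$;
- $|u_k(x)-y|+\|Du_k(x)-g\|\le K\delta_k^{1/2}$, in the center coordinate.

Approaches can be composed, inverted and conjugated by $f$, and a constant sequence is an approach. So the derivatives of approaches from $0$ to $0$ form a group $H\subset GL(E^c)$, normalized by $A_0$.

**Lemma 3.2.** *For every $y\in\mathbb T^N$ there is an approach from $0$ to $y$, with $K$ independent of $y$ and derivative $g_y=I+O(\varepsilon)$. If $y'\in W^c(y)$ is at distance $t\le1$ from $y$, some approach from $0$ to $y'$ has derivative within $C_\varepsilon t^{1/2}$ of $g_y$.*

*Proof.* Start with a word $u_0$ of length bounded in terms of $\varepsilon$, close to a translation, that takes $0$ to a point of $W^c(y)$ within $\varepsilon$ of $y$.

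Suppose that $p_k=u_k^{-1}(y)$ satisfies $|p_k|\le C_1\varepsilon\delta_{k-1}^{1-\gamma}$. Round its coordinates in the basis $(w_{k,i}(0))_i$ to integers $N_i=O(\delta_k^{-2\gamma})$. Put $v=\prod_iw_{k,i}^{N_i}$ and $u_{k+1}=u_kv$. On $\frac12B_k$, the word $v$ is $O(\varepsilon\delta_k^{1-3\gamma})$-close to the identity in $C^{10}$. Moreover
$$|v(0)-p_k|\le C\varepsilon\delta_k^{1-\gamma}+O(\varepsilon^2\delta_k^{2-6\gamma}),$$
with $C$ independent of $C_1$. So the induction continues for $C_1$ large and $\varepsilon$ small. The corrections sum geometrically, which proves the first claim.

For $y'$, restart the induction from $u_k$, where $\varepsilon\delta_k\asymp t$. $\square$

Consider a bundle associated with $E^c_f$ by a smooth action of $GL(d)$ on a manifold. Examples are tensors, subspaces, and conformal structures on subquotients. A section is called *invariant* if it is continuous and preserved by all words.

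**Proposition 3.3.** *Evaluation at $0$ is a bijection from invariant sections to $H$-fixed points of the fiber. An invariant section satisfies $\sigma(y)=g_y\sigma(0)$. It is $C^6$ along center leaves, with derivatives continuous on $\mathbb T^N$.*

*Proof.* By continuity, an invariant section is preserved by derivatives of approaches. Conversely, suppose $\sigma(0)$ is fixed by $H$. Then $\sigma(y)=g\sigma(0)$ does not depend on the approach from $0$ to $y$. This section is preserved by words and is $\frac12$-Hölder along center leaves. Hence it is continuous.

For smoothness, put $\delta=\delta_k$ and $\Phi_t=\exp(t_1X_{k,1})\cdots\exp(t_dX_{k,d})$, with $|t|\le\delta^{O(\gamma)}$. The map $t\mapsto\Phi_t(0)$ is a chart covering a ball of radius $\delta^{O(\gamma)}$. For $t\in\varepsilon\delta\mathbb Z^d$, the map $\Phi_t$ is $\delta^{1-O(\gamma)}$-close in $C^1$ to a word. So on that ball $\sigma$ is within $\delta^{1/3}$ of the section $\Phi_t(0)\mapsto D\Phi_t(0)\sigma(0)$, whose $C^8$ norm is at most $\delta^{-O(\gamma)}$.

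Take $\delta\asymp\rho^{30}$. Then on $B(0,\rho)$ the section $\sigma$ is within $O(\rho^{15/2})$ of a polynomial of degree $7$. The words $u_k$ of Lemma 3.2 carry this estimate to every point. Campanato's criterion gives uniform $C^7$ bounds along center leaves. Interpolation gives continuity of the lower derivatives. $\square$

The subspace $\sum_{g\in H}(g-I)E^c$ is preserved by $H$ and $A_0$. It defines an invariant subbundle $E^0\subset E^c_f$, which is also $f$-invariant. Let $d_0$ be its rank.

**Lemma 3.4.** *For every small $\delta$ and every $y$, there are closed words $\ell_1,\dots,\ell_{d_0}$ with the following properties on a center ball of radius $\delta^{O(\gamma)}$ around $y$. Their sizes are at most $\delta^{-C}$, and $\ell_i=\mathrm{id}+\delta Y_i$. Here $\|Y_i\|_{C^3}\le\delta^{-O(\gamma)}$, and the matrix $(Y_1,\dots,Y_{d_0})$ has conorm at least $\delta^{O(\gamma)}$.*

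*Proof.* Take $\delta_k\asymp\delta$. Fix finitely many $g\in H$ such that the spaces $(g-I)E^c$ span $E^0(0)$. Among the vectors $(g-I)X_{k,i}(0)$ we can select $d_0$ with conorm at least $\delta^{O(\gamma)}$.

Let $u$ be the term of an approach with derivative $g$ at a scale $\delta^{K\gamma}$, where $K=K(N)$ is large. The commutator $[u,w_{k,i}]$ is closed. In $C^3$ it equals
$$\mathrm{id}+\varepsilon\delta_k(u_*X_{k,i}-X_{k,i})+O(\delta^{2-O(\gamma)}).$$
On $B(0,\delta^{K\gamma/2})$, the field in parentheses is $(g-I)X_{k,i}(0)+O(\delta^{K\gamma/2-\gamma})$. This settles the case $y=0$. For general $y$, conjugate by the term at scale $\delta^{4K\gamma}$ of the approach in Lemma 3.2. $\square$

**Corollary 3.5.** *The orbit of $0$ under closed words is not contained in an embedded $C^2$ submanifold of $W^c(0)$ of dimension less than $d_0$.*

*Proof.* Otherwise the vectors $\delta Y_i(0)$ would lie within $\delta^{2-O(\gamma)}$ of its tangent space. $\square$

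## 4. The linear factor

**Proposition 4.1.** *There is an $A$-invariant splitting $\mathbb R^N=P\oplus V$, with $V\subset E^c$, and a $C^5$ change of coordinates $x\mapsto x^P+h(x)$ of the torus, with $h$ taking values in $V$. In the new coordinates,*
$$f(x)-Ax\in P,\qquad P=E^s_f\oplus E^0\oplus E^u_f.$$
*The bundle $E^0$ integrates to leaves $W^0$ that are graphs over $P^c=P\cap E^c$. They are dense in $\mathbb T^N$ if $d_0>0$.*

*Proof.* The annihilator of $E^0(0)$ consists of the $H$-fixed covectors. Each one defines an invariant $1$-form $\omega$ along center leaves. The form $d\omega$ is invariant too, so $d\omega=d\omega(0)+O(\varepsilon|d\omega(0)|)$. Its averages on large center balls tend to zero, because $\omega$ is bounded. Hence $d\omega=0$.

For a closed word $\ell$, the function $\tau_\ell(x)=\int_x^{\ell(x)}\omega$ is continuous, periodic and constant along center leaves. These leaves are dense, so it is constant. Thus $\tau$ is a homomorphism, invariant under conjugation by words, and $\tau_{c(y,z)}$ is additive in each variable. Since it is $O(1+|y|+|z|)$, it vanishes.

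The primitive of $\omega$ on $W^c(0)$ vanishing at $0$ therefore extends to a function $h_\omega$ on $\mathbb R^N$ preserved by all words. Its center differential is $\omega$. The differences $h_\omega(x+n)-h_\omega(x)$ are constant, so $h_\omega$ is a linear form $\xi_\omega$ plus a periodic function.

The restriction $\xi_\omega|E^c$ is the mean of $\omega$, hence equals $\omega(0)+O(\varepsilon|\omega(0)|)$. Also $h_\omega f=h_{f^*\omega}$. So the forms $\xi_\omega$ make up an $A$-invariant space that restricts injectively to $E^c$. It is therefore the dual of an invariant subspace $V\subset E^c$. Let $P$ be the invariant complement.

Together the $h_\omega$ give a map $h:\mathbb R^N\to V$ with $hf=Ah$. It is constant on strong leaves and uniformly $C^6$ on center leaves. Journé's theorem [J], applied twice, shows that it is $C^5$. Its derivative is close to the projection onto $V$, so $x^P+h(x)$ induces a diffeomorphism of the torus.

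Finally, the homeomorphism $(h^s,h^u,h,x^{P^c})$ sends the leaves $W^0$ to the translates of $P^c$. This gives density. $\square$

From now on we use these coordinates. We identify $E^0$ with $P^c$ by projection, so that $g_y|E^0=I+O(\varepsilon)$.

## 5. A rigidity property of the holonomies

**Theorem 5.1.** *If $d_0>0$, the group $H$ preserves no probability measure on $\mathbb P(E^0(0)^*)$.*

Suppose that it preserves one. We need two lemmas under this assumption.

**Lemma 5.2.** *There is an invariant subbundle $E^1\subsetneq E^0$ and an invariant conformal structure on $\bar E=E^0/E^1$, both preserved by $f$. The rank $k$ of $\bar E$ is even. The bundle $E^1$ is integrable, and the conformal structure descends to the space $Y_x$ of its leaves in $W^0(x)$.*

*Proof.* Averaging under $A_0$ gives a measure invariant under $\Gamma=\langle H,A_0\rangle$. Consider the subspaces of least dimension having positive measure. Those of largest measure form a finite set. Let $\Gamma_0$ be the normal subgroup of finite index fixing each of them. By Furstenberg's lemma [F], $\Gamma_0$ acts on each of them by a group that is bounded modulo scalars.

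For a homomorphism $\chi:\Gamma_0\to\mathbb R_{>0}$, put
$$N_\chi=\Big\{\omega:\sup_{g\in\Gamma_0}|g\omega|/\chi(g)<\infty\Big\}.$$
Some $N_\chi$ is nonzero. The nonzero ones are linearly independent: given finitely many characters, iterate an element on which they all differ. So $\Gamma$ permutes at most $d$ such spaces, and $A_0^{d!}$ preserves each one.

Since $A$ is pseudo-Anosov, $A_0^{d!}$ has simple nonreal spectrum. Thus each $N_\chi$ is a sum of eigenplanes of $A_0$.

By Proposition 3.3, the unordered family $\{N_\chi\}$ extends to an invariant section. It stays $O(\varepsilon)$-close to a family of distinct $A$-invariant subspaces, so it splits into continuous subbundles. Words are isotopic to the identity through words, so they preserve each subbundle. Hence $\Gamma$ preserves each $N_\chi$ and acts on it boundedly modulo scalars. Let $E^1$ be the annihilator of one of these subbundles. Its quotient carries the required conformal structure.

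The obstruction to integrability of $E^1$ is the bracket tensor $\Lambda^2E^1\to\bar E$. When it vanishes, the obstruction to descent is the Lie derivative of the conformal structure, a tensor $E^1\to\operatorname{End}\bar E$. Both are invariant sections, and their values at $0$ are fixed by $A_0$. On these tensor spaces, the eigenvalues of $A_0$ are close to products of three center eigenvalues of $A$. By non-resonance both tensors vanish at $0$, and hence everywhere. $\square$

The leaves of $E^1$ are entire graphs of small slope over a subspace of $P^c$. Using a linear transversal, we identify $Y_x$ with $\mathbb R^k$, carrying a $C^5$ conformal structure of bounded dilatation. Words and $f$ induce conformal maps between the spaces $Y_x$. A closed word moves points of $Y_x$ by at most a constant times its number of legs.

**Lemma 5.3.** *Each $Y_x$ is conformally equivalent to Euclidean space, by a uniformly quasiconformal map of $\mathbb R^k$.*

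*Proof.* For $k=2$ this is the measurable Riemann mapping theorem. Let $k\ge4$. The Weyl tensor is an invariant section, so it vanishes everywhere or nowhere.

Suppose it vanishes nowhere. Normalizing its length gives an invariant metric on $\bar E$, hence a complete metric on $Y_0$. Let $G$ be the closure of the closed words in the isometry group of $Y_0$. It is a connected Lie group. By Corollary 3.5 it acts transitively.

Conjugates of small commutators $c(y,z)$ have uniformly small displacement on $Y_0$, and so do all their $G$-conjugates. Their logarithms therefore lie in the ideal $\mathfrak b$ of vectors with bounded adjoint orbit. So the connected subgroup with algebra $\mathfrak b$ is dense in $G$.

The adjoint action on $\mathfrak b$ is bounded, so $\mathfrak b$ is the sum of its center and a compact semisimple ideal. The latter generates a compact normal subgroup of $G$. Since $Y_0$ is contractible, the point stabilizers are maximal compact subgroups. They all contain this normal subgroup, which is therefore trivial. Thus $G$ is abelian and $Y_0$ is flat, a contradiction.

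So the Weyl tensor vanishes, and there is a conformal developing map $Y_x\to S^k$. It is a quasiconformal immersion of $\mathbb R^k$. By Zorich's theorem [Z], such an immersion is injective when $k\geq3$. A quasiconformal image of $\mathbb R^k$ in $S^k$ omits exactly one point. $\square$

*Proof of Theorem 5.1.* Let $\mathcal V$ be the space of continuous sections of $\bar E$ that descend to parallel vector fields on every Euclidean space $Y_x$. The leaves $W^0$ are dense, so $\dim\mathcal V\le k$.

Words and $f$ act on $\mathcal V$, and the eigenvalues of $f$ there have modulus close to $1$. The derivative of the action of $\varphi^s$ is a linear map $E^s\to\operatorname{End}\mathcal V$ intertwining $A$ with conjugation by $f$. Comparing moduli of eigenvalues shows that it is zero. The same holds for $\varphi^u$. So words act trivially on $\mathcal V$.

A closed word $\ell$ acts on $Y_x$ as a similarity. It has bounded displacement in a quasiconformal coordinate. By quasisymmetry its Euclidean displacement is sublinear, so it is a translation. Normalized uniformizations depend continuously on $x$ in $C^1_{\rm loc}$. The translation vectors therefore define an element $\tau_\ell\in\mathcal V$.

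As in Section 4, $\tau_{c(y,z)}$ is additive in each variable. Suppose it is nonzero for some $y,z$. By Proposition 3.3 it is nearly constant in linear coordinates. Hence $c(Ly,Lz)$, which is the time $L^2$ map of its flow, moves points by at least $cL^2$. But this word has $O(L)$ legs, a contradiction.

So all closed words preserve each leaf of $E^1$. This contradicts Corollary 3.5. $\square$

## 6. Transport of densities

Let $\mu$ be the invariant volume in our coordinates. We work on a space $\mathcal L$ that is either $\mathbb R^N$ or a plane $x+P$. In the second case "center" refers to $W^0$, and we write $\mu$ for the measure on the plane with the same density. The map $f$ preserves these measures on the planes, since $|\det A|_V|=1$.

Choose Hölder volume elements on the three bundles whose product is $\mu$, the center one being Lebesgue measure in the linear coordinate. Then the Jacobians of $f$ satisfy $J^sJ^cJ^u=1$. The conditional measures of $\mu$ on unstable leaves are proportional to
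$$d\mu^u_p=\rho^u_p\,d\mathrm{vol}^u,\qquad\rho^u_p(p')=\prod_{j\ge1}\frac{J^u(f^{-j}p)}{J^u(f^{-j}p')}.$$

Fix a compactly supported Lipschitz probability density $\beta$ on $E^u$, positive near $0$. For an integer $J\ge0$ put
$$k^u_z(p)=\frac{\beta(A^J(h^u(p)-z))}{\int\beta(A^J(h^u-z))\,d\mu^u_p},\qquad K^u_z\psi(p)=k^u_z(p)\int\psi\,d\mu^u_p.$$
On every unstable leaf, $k^u_z\,\mathrm{vol}^u$ is a probability measure whose support has diameter $O(e^{-cJ})$. The function $\psi-K^u_z\psi$ has zero $\mu^u$-integral on every leaf. Define $k^s_y$ and $K^s_y$ in the same way, using $f^{-1}$.

For a density $b$ on the center leaf $\{h^s=y,\ h^u=z\}$, define its thickening
$$b^\sharp(p)=b(p^c)\,k^s_y(p)\,k^u_z(p).$$

**Lemma 6.1.** (a) *If $b'$ is the push-forward of $b$ by the leg $\varphi^u_{z'-z}$, then*
$$|K^u_{z'}b^\sharp-b'^\sharp|\le Ce^{-cJ}\|b\|_{C^\theta}\,1_B^\sharp,$$
*where $B$ is a bounded-distance neighborhood of $\operatorname{supp}b'$. The same holds for stable legs.*

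(b) *Let $\psi$ be Lipschitz and supported in a bounded ball meeting the center leaf. Let $b$ be the density obtained by projecting $\psi\mu$ onto that leaf, first along unstable leaves and then along stable leaves. Then $\|b\|_{C^\theta}\le C\|\psi\|_{\rm Lip}$, and*
$$|K^s_yK^u_z\psi-b^\sharp|\le Ce^{-cJ}\|\psi\|_{\rm Lip}\,1_B^\sharp$$
*for a bounded center ball $B$.*

(c) *For large $J$, we have $\int1_B^\sharp\,d\mu\le C$ for all unit center balls $B$.*

*Proof.* Apply $f^{-J}$ to the denominator of $k^s_y(p)$. It becomes $\prod_{j=1}^JJ^s(f^{-j}p)$ times a uniformly Hölder function of $f^{-J}p$, which is bounded below on the support.

Let $p,p'$ be at bounded distance in one unstable leaf. The numerators of $k^s_y(p)$ and $k^s_y(p')$ agree, and the backward orbits converge exponentially. Since $J^sJ^cJ^u=1$,
$$k^s_y(p)\,\rho^u_{p'}(p)=\big(1+O(e^{-cJ})\big)\,k^s_y(p')\prod_{j\ge1}\frac{J^c(f^{-j}p)}{J^c(f^{-j}p')}.\tag{1}$$
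The product is the Jacobian of the holonomy between center leaves, from $p'$ to $p$. Integrating (1) against $b\,k^u_z\,d\mathrm{vol}^u$ gives (a).

For (b), put $\psi_1(p)=\int\psi\,d\mu^u_p$. It is Hölder, and on center-stable leaves it is the density of the unstable projection of $\psi\mu$. Integrate the stable version of (1) against $\psi_1\,d\mathrm{vol}^s$.

For (c), apply (b) to positive bumps $\psi$ and integrate. After taking the supremum over balls, the error term is absorbed. $\square$

### 6.1. Separating the two foliations

Let $\hat M$ be the bundle of lines in $(E^0)^*$. The map $f$ and the words act on $\hat M$, so strong leaves lift to it. Lemma 6.1(a) holds on $\hat M$ with the same proof, where $b$ is a density in the base and a function in the fiber.

Let $\mathcal A^u$ be the span of the Hölder functions on $\hat M$ that are supported over a foliation box and have zero $\mu^u$-integral on every lifted plaque. Define $\mathcal A^s$ likewise.

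**Proposition 6.2.** *There are $\alpha^u\in\mathcal A^u$ and $\alpha^s\in\mathcal A^s$ with $\alpha^u+\alpha^s\ge1$ on $\hat M$.*

*Proof.* Otherwise the Hahn–Banach theorem gives a probability measure $\nu$ annihilating $\mathcal A^u+\mathcal A^s$. Its conditional measures on lifted strong leaves are then $\mu^u$ and $\mu^s$.

Take $\mathcal L=\mathbb R^N$ and lift $\nu$ periodically. Let $m_J$ be the supremum of $\int1_B^\sharp\,d\nu$ over unit center balls. Consider the functionals $b\mapsto m_J^{-1}\int b^\sharp\,d\nu$. By Lemma 6.1(a), each leg preserves them up to $O(e^{-cJ})$.

Transport an almost maximizing ball in a fundamental domain to $W^c(0)$, and let $J\to\infty$ along a subsequence. We get a nonzero Radon measure $\Lambda$ on $\hat M|W^c(0)$. It satisfies $\Lambda(w_*b)=\Lambda(b)$ for every word $w$ preserving $W^c(0)\subset\mathbb T^N$. By Lemma 3.2, it gives positive mass to the part over any ball around $0$.

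Rescale the base by $1/t$ and normalize the mass over the unit ball. Take $\delta_k\asymp t^2$. After rescaling, products of the $w_{k,i}$ approximate every translation in $C^1_{\rm loc}$ as $t\to0$. So the rescaled measures are locally bounded, and a subsequence converges to $\mathrm{Leb}\times\nu_0$ with $\nu_0\ne0$.

Now let $u_k$ be an approach with derivative $g\in H$, and choose $\delta_k^{1/2}\ll t\ll\delta_k^\gamma$. The rescaled words converge to $g$. Hence $g_*\nu_0=\nu_0$ for all $g\in H$, contradicting Theorem 5.1. $\square$

### 6.2. A Poincaré inequality along $P$

Using $k^u_z$ with $J=0$, define the averaging operator
$$S^ug(p)=\int\beta(h^u(p)-z)\Big(\int_{W^u(p)}g\,k^u_z\,d\mathrm{vol}^u\Big)dz,$$
and define $S^s$ likewise. These are self-adjoint Markov operators on $L^2(\mu)$, with $0\le S^\sigma\le1$. From now on, norms without a subscript are $L^2$ norms. Put
$$e_g(p)=\tfrac12\sum_{\sigma=s,u}S^\sigma\big(|g-g(p)|^2\big)(p),\qquad\mathcal D(g)^2=\int_{\mathbb T^N}e_g\,d\mu=\sum_\sigma\langle g-S^\sigma g,g\rangle.$$
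Let $\Pi_R$ be convolution along $P$ with a smooth compactly supported probability kernel at scale $1/R$.

**Proposition 6.3.** *For fixed $L$, all $R\ge1$ and all small $\delta$,*
$$\Big\|\sup_{w\in P,\ |w|\le L}|\Pi_Rg(\cdot+w)-\Pi_Rg|\Big\|\le CR^C\big(\delta^c\|g\|+\delta^{-C}\mathcal D(g)\big).$$

*Proof.* Work on the plane $x+P$. Let $\psi$ have zero mean, Lipschitz norm at most $1$ and support in $B(x,L+C)$. Let $\eta^2$ be the integral of $e_g$ over $B(x,\delta^{-C})$. We first claim that
$$\Big|\int g\psi\,d\mu\Big|\le C\delta^c\|g\|_\infty+\delta^{-C}\eta.\tag{2}$$

Assume $\|g\|_\infty\le1$ and put $\lambda(b)=\int g\,b^\sharp\,d\mu$. Suppose a function has zero integral on strong plaques of bounded size. By Cauchy–Schwarz on each plaque, its pairing with $g$ is at most $C\eta$ times its $L^2$ norm. Also $k^s_y,k^u_z\le Ce^{CJ}$. So Lemma 6.1, applied to each leg, gives
$$|\lambda(\ell_*b)-\lambda(b)|\le\delta^{-C}\big(e^{-cJ}+e^{CJ}\eta\big)\|b\|_{C^1}$$
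for closed words $\ell$ of size at most $\delta^{-C}$. Choose $J\asymp\log(1/\delta)$ so that this is at most $(\delta^2+\delta^{-C}\eta)\|b\|_{C^1}$.

By Lemma 6.1(b), it suffices to bound $\lambda(b)$ for a Hölder density $b$ of integral zero. If $d_0=0$, then $b=0$. Otherwise smooth $b$ at scale $\delta^\gamma$, which changes $\lambda(b)$ by $O(\delta^c)$. Write the result as the divergence of a compactly supported field.

A partition of unity and Lemma 3.4 express this divergence as a sum of $\delta^{-O(\gamma)}$ terms $\operatorname{div}(b_iY_i)$, with $\|b_i\|_{C^2}\le\delta^{-O(\gamma)}$. Here we use that closed words preserve each leaf $W^0$, so that the $Y_i$ give frames on it. Since
$$(\ell_i)_*b_i-b_i=-\delta\operatorname{div}(b_iY_i)+O(\delta^{2-O(\gamma)}),$$
summing over $i$ proves (2).

For general real $g$, let $a$ be its $L^2$ norm on $B(x,L+C)$. Truncate $g$ at height $a\delta^{-c/2}$. This does not increase $e_g$, and it changes $\int g\psi\,d\mu$ by $O(a\delta^{c/2})$. So (2) holds with $a$ in place of $\|g\|_\infty$ and a smaller $c$.

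Apply this to the kernel of $g\mapsto\Pi_Rg(x+w)-\Pi_Rg(x)$, whose Lipschitz norm is $O(R^C)$. Then square and integrate in $x$. $\square$

## 7. High frequencies

Put $Ug=g\circ f$, $S^s_m=U^mS^sU^{-m}$ and $S^u_m=U^{-m}S^uU^m$. For $m>0$ these operators average over long strong plaques. Let $\Delta_R$ be any Fourier multiplier $\phi(\xi/R)$, $\xi\in P^*$, where $\phi$ lies in a bounded set of smooth functions supported in a fixed annulus.

**Proposition 7.1.** *For every small $a>0$ there is $c>0$ such that, with $m=\lfloor a\log R\rfloor$,*
$$\|S^u\Delta_RS^s_m\|\le CR^{-c}.$$

We need two lemmas. Write $\alpha^\sigma_m=\sum_{0\le j<m}\alpha^\sigma\circ f^j$ on $\hat M$.

**Lemma 7.2.** *On every lifted unstable plaque of bounded size, the set $\{\alpha^u_m\ge m/4\}$ has volume at most $Ce^{-cm}$.*

*Proof.* On a lifted leaf put
$$Z_j=\int e^{-d_u(x,\cdot)}e^{t\alpha^u_j}\,d\mu^u_x.$$
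The density $\rho^u_x$ and the leaf volume grow polynomially, so $Z_0\le C$.

The function $\alpha^u\circ f^j$ is a sum, with bounded overlap, of functions of zero integral on $f^{-j}$-images of plaques. On each such image, the weight in $Z_j$ is constant up to a factor $1+O(t+e^{-cj})$. Expanding $e^{t\alpha^u\circ f^j}$ gives
$$Z_{j+1}\le(1+Ct^2+Cte^{-cj})Z_j.$$
Take $t$ small and apply Markov's inequality. $\square$

The center foliation need not be absolutely continuous. The next lemma replaces it at the frequency under study.

**Lemma 7.3.** *Given $R$ large, a bounded unstable foliation box in a plane $x+P$ has coordinates $(v,z,\sigma)\in P^c\times E^u\times E^s$ with the following properties.*

1. *The unstable plaques are the sets where $(v,\sigma)$ is constant, and $z=p^u$.*
2. *The density of $\mu$ varies by a bounded factor when $z$ varies arbitrarily and $v$ varies by $O(R^{-1/2})$.*
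3. *For $|t|=O(R^{-1/2})$, adding $t$ to $v$ sends $p$ to $p+L(p)t+O(|t|^{1+\theta}+R^{-2})$. Here $L(p)t\in E^0\oplus E^u_f$, and its $E^0$ component is the holonomy image of $t$ from a base point of the plaque.*

*Proof.* Choose the base points on one center-stable leaf of the plane. On that leaf, let $v$ be the linear center coordinate and put $\sigma=(f^{-J}p)^s$, with $J=\lceil C_1\log R\rceil$. Extend $v$ and $\sigma$ as constants along unstable plaques.

By cone invariance, the level sets of $\sigma$ in the center-stable leaf are graphs over $P^c$. The density of $\mu$ is comparable to $\prod_{j=1}^JJ^s(f^{-j}p)$, evaluated at the base point.

The constant $C_1$ will depend only on $A$. So we may assume that the center rates are so close to $1$ that points of a level set at distance $O(R^{-1/2})$ stay within $O(R^{-1/4})$ for $J$ backward iterates. This gives 2.

It also shows that each of two such points lies within $O(e^{-cJ})$ of the true center leaf of the other. By Hölder continuity of the unstable foliation, for $C_1$ large this moves the plaque by $O(R^{-2})$. Inside a center-unstable leaf the unstable foliation is $C^2$, which gives 3. $\square$

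*Proof of Proposition 7.1.* The operators act along the planes $x+P$ with rapidly decaying kernels. So it suffices to prove a uniform bound on these planes, and then average over large balls.

*Symbols.* Put $\Lambda=e^{C_0m}$, with $C_0$ large. It bounds the first two derivatives of $f^{\pm m}$ and the Hölder constants of $\alpha^\sigma_m$. We use bounded symbols $b(p,\xi)$ supported in $|\xi|\le\Lambda^CR$. They are smooth in $\xi$ at scale $R\Lambda^{-C}$, and Hölder in $p$ at scale $\Lambda^{-C}$.

The kernel of $\operatorname{Op}(b)$ has mass at most $\Lambda^C$ and decays rapidly beyond distance $\Lambda^C/R$. Call an operator *negligible* if its norm is $O(\Lambda^CR^{-\theta/2})$. For $a$ small this is $O(e^{-m})$.

Freezing $p$ on cubes of side $R^{-1/2}$ makes a negligible error, by Schur's test. Plancherel's theorem then gives $\|\operatorname{Op}(b)\|\le C$. In the same way, for real $b$, the operator $\operatorname{Op}(b)$ is self-adjoint up to a negligible error. Linearizing $f^m$ in the kernel shows that
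$$U^{-m}\operatorname{Op}(b)U^m=\operatorname{Op}(b\circ f^{-m})$$
up to a negligible error, where $f$ acts on the cotangent bundle.

*A partition.* Let $\xi^s,\xi^0,\xi^u$ be the restrictions of $\xi$ to the three bundles, and fix a large $K$. Say that a symbol has *unstable type* if it is supported in one of the regions

- (i) $|\xi^u|\ge R\Lambda^{-K}$;
- (ii) $|\xi^u|\le2R\Lambda^{-K}$, $\ |\xi^0|\ge R/\Lambda$, and $\alpha^u_m(p,[\xi^0])\ge m/3$.

Define *stable type* in the same way, using $\xi^s$ and $\sum_{j=1}^m\alpha^s\circ f^{-j}$.

Suppose $|\xi|\asymp R$, that $\xi^u$ is small at time $0$, and that $\xi^s$ is small at time $m$. Then $|\xi^0|\asymp R$. By Proposition 6.2, either $\alpha^u_m\ge m/2$ or $\alpha^s_m\ge m/2$. Hence
$$\phi(\xi/R)=b_1+b_2+b_3+b_4,$$
where $b_1,b_2$ have unstable type and $b_3\circ f^{-m},\,b_4\circ f^{-m}$ have stable type. By conjugation, adjoints and time reversal, it remains to prove
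$$\|S^u\operatorname{Op}(b)\|\le Ce^{-cm}\quad\text{for $b$ of unstable type.}\tag{3}$$

*Proof of (3).* Put $\Phi=\operatorname{Op}(b)g$. By Jensen's inequality, it suffices to estimate the plaque averages $\int\kappa\,\Phi\,dz$ in the boxes of Lemma 7.3. Here $\kappa$ is a uniformly Hölder weight with compact support in each plaque. The local estimates are then summed with bounded overlap.

In case (i), choose a Fourier multiplier in $z$ that vanishes near zero and equals $1$ at the $z$-frequencies of all $(p,\xi)\in\operatorname{supp}b$. Linearizing the plaques in the kernel shows that it fixes $\Phi$ up to a negligible error. Its kernel has integral zero and $\kappa$ is Hölder, so the average is negligible.

In case (ii), put $\zeta=L(p)^*\xi$. Transport $[\zeta]$ from the base point to $p$ by holonomy. The result is within $O(\Lambda^{1-K})$ of $[\xi^0]$. For $K$ large, we can therefore choose a symbol $b'(p,\zeta)$ that equals $1$ at all these pairs and is supported where $\alpha^u_m\ge m/4$ at the transported direction.

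Let $b'$ act in the variable $v$, with its kernel truncated at distance $R^{-1/2}$. By Lemma 7.3(3) it fixes $\Phi$ up to a negligible error. Indeed, if the translation by $t$ is replaced by $p\mapsto p+L(p)t$, the untruncated operator fixes $\Phi$ exactly. This replacement changes the composed kernel by $O(\Lambda^CR^{-\theta})$ in Schur norm.

Now freeze $\kappa b'$ in $v$ on cubes of side $R^{-1/2}$. Let $\hat\Phi$ be the Fourier transform in $v$ of $\Phi$ restricted to the tripled cube. For fixed $\sigma$ and $\zeta$, Lemma 7.2 shows that the support of $b'$ in $z$ has volume $O(e^{-cm})$. Hence
$$\Big|\int\kappa\,b'\,\hat\Phi(\zeta,z,\sigma)\,dz\Big|^2\le Ce^{-cm}\int|\hat\Phi(\zeta,z,\sigma)|^2\,dz.$$
Plancherel's theorem and Lemma 7.3(2) give (3). $\square$

## 8. End of the proof

Write $S_j=S^u_j$. The kernel of $S_0$ relative to $\mu^u$ is Lipschitz in $h^u$. So Schur's test gives
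$$\|S_jS_i-S_j\|+\|S_iS_j-S_j\|\le Ce^{-c(j-i)},\qquad j\ge i.\tag{4}$$
Fix $\psi$ with zero mean and $\|\psi\|_{\rm Lip}\le1$. Put $G_t=S_0U^t\psi$, so that $\|G_t\|=\|S_t\psi\|$.

**Proposition 8.1.** *There is $b>0$ such that $\|S_n\psi\|\le Ce^{-cn^b}$.*

Let $m=\lfloor n^b\rfloor$, where $b$ will be chosen at the end and $n$ is large.

**Lemma 8.2.** *There is $c_1>0$ such that, for $t\le n$, the function $G_t$ is within $e^{-c_1m}$ in $L^2$ of a function of Lipschitz norm at most $e^{Cm}$.*

*Proof.* The function $U^t\psi$ has Lipschitz norm at most $e^{Ct}$. For $R\ge e^{2Ct}$ this gives $\|\Delta_RU^t\psi\|\le CR^{-1/2}$.

For smaller $R$, we have $j=\lfloor a\log R\rfloor\le t/2$ if $a$ is small. Then $U^t\psi=S^s_jU^t\psi+O(e^{-ct})$, and Proposition 7.1 applies. In both cases $\|S_0\Delta_RU^t\psi\|\le CR^{-c}$. Summing over dyadic $R$ gives
$$\|G_t-\tilde G_t\|\le Ce^{-cm},\qquad\tilde G_t=S_0\Pi_{e^m}U^t\psi.$$
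The function $\tilde G_t$ is bounded, and is Hölder along $P$ with constant $Ce^m$.

It remains to control the translations $\tau_v$, $v\in V$. By (4),
$$G_{t+m}=S_0U^m\tilde G_t+O_{L^2}(e^{-cm}).$$
The vector $f^m(x+v)-f^m(x)-A^mv$ lies in $P$ and has length at most $e^{Cm}|v|$. Also, the plaque $W^u_{\rm loc}(x+v)-v$ lies in $x+P$. It is $O(|v|^\theta)$-close to $W^u_{\rm loc}(x)$, and so are the averaging weights. Therefore
$$\tau_vS_0U^m\tilde G_t=S_0U^m\tau_{A^mv}\tilde G_t+O(e^{Cm}|v|^\theta).$$

Let $\omega_t$ be the supremum of $\|\tau_vG_t-G_t\|$ over $v\in V$ with $|v|\le e^{-C'm}$, where $C'$ is large. Since $A|V$ is an isometry and $S_0U^m$ is a contraction, we get $\omega_{t+m}\le\omega_t+Ce^{-cm}$. For $t<m$ we have $\omega_t\le Ce^{-cm}$ directly. So $\omega_t\le Cne^{-cm}$, and a mollification of $G_t$ at scale $e^{-C'm}$ has the required properties. $\square$

*Proof of Proposition 8.1.* Suppose $\|G_n\|>e^{-c_1m/2}$. Put $M=Km$, with $K$ a large even integer, and $\eta=(mM/n)^{1/2}$.

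*An almost invariant function.* By (4), $\|G_t\|\ge\frac12e^{-c_1m/2}$ for $t\le n-M$. By the pigeonhole principle, some multiple $t$ of $M$ satisfies $\|G_{t+M}\|\ge(1-C\eta^2)\|G_t\|$. By (4) again, $\|G_{t+M}\|=\|S_MG_t\|+O(e^{-cM})$.

Normalize the approximation of $G_t$ given by Lemma 8.2. Since $0\le S_M\le1$, we get a function $F$ with
$$\int F\,d\mu=0,\qquad\|F\|=1,\qquad\|F\|_{\rm Lip}\le e^{Cm},\qquad\|F-S_MF\|\le C\eta.$$

Put $F_j=U^jF$ and $j_0=C_2m$, where $C_2$ is a large integer independent of $K$. For $j_0\le j\le M/2$, inequality (4) and contraction along stable leaves give
$$\|F_j-S^uF_j\|\le C\eta,\qquad\|F_j-S^s_iF_j\|\le e^{-m}\quad(0\le i\le j/2).$$
In particular $\mathcal D(F_j)\le C\eta$.

*It is almost constant along $P$.* The Lipschitz norm of $F_j$ is at most $e^{Cj}$, so frequencies above $e^{2Cj}$ contribute an exponentially small amount. For each of the $O(M)$ lower dyadic frequencies, Proposition 7.1 gives
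$$\|\Delta_RF_j\|^2=\langle\Delta_R^*\Delta_RF_j,F_j\rangle\le C(R^{-c}+\eta).$$
Take $R=M^{K_1}$ and $\bar F_j=\Pi_RF_j$. Then
$$\|F_j-\bar F_j\|^2\le C(M^{-cK_1}+M\eta).$$

Apply Proposition 6.3 with $\delta=M^{-K_2}$ and $L=\sup|f-A|$. Choose $K_1$ large, then $K_2$ large. Finally choose $b$ so small that $\eta$ is below a sufficiently high power of $1/M$. We obtain
$$\|F_j-\bar F_j\|+\Big\|\sup_{w\in P,\ |w|\le L}|\bar F_j(\cdot+w)-\bar F_j|\Big\|\le M^{-2}.\tag{5}$$

*Its evolution is almost linear.* Since $f(x)-Ax\in P$, inequality (5) gives $\|F_{j+1}-F_j\circ A\|\le CM^{-2}$. Add these estimates in $L^2(\mathrm{Leb})$, where $A$ acts isometrically. With $i=M/2-j_0$, we get
$$\|F_{M/2}-F_{j_0}\circ A^i\|\le C/M.$$

Up to $o(1)$ in $L^2$, the function $F_{j_0}$ has only frequencies $k\in\mathbb Z^N$ with $|k|\le e^{C_3m}$, where $C_3$ does not depend on $K$. By Katznelson's lemma [K], the restriction of a nonzero integer covector $k$ to $E^u$ has norm at least $c|k|^{-N}$. So for $K$ large, $A^i$ takes each of these nonzero frequencies to one whose restriction to $P$ has norm at least $e^m$.

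By (5), $F_{M/2}$ has only $o(1)$ of its norm at such frequencies. Thus $F_{j_0}$ is within $o(1)$ of a constant. This is impossible, since it has mean zero and norm one. $\square$

*Proof of Theorem 1.1.* Let $\psi,\psi'$ be Lipschitz, with $\psi$ of mean zero, and put $j=\lfloor n/2\rfloor$. Then $U^{-n}\psi'=S_jU^{-n}\psi'+O(e^{-cn})$. Hence
$$\langle U^n\psi,\psi'\rangle=\langle S_j\psi,U^{-n}\psi'\rangle+O(e^{-cn})=O(e^{-cn^b}).$$
For Hölder functions, mollify at scale $e^{-c'n^b}$ with $c'$ small. Replacing $b$ by $b/2$ absorbs the constant in the exponent. $\square$

*Proof of Theorem 1.2.* In the last proof we may replace $\psi'$ by a product of Hölder functions composed with nonpositive powers of $f$. Such products are uniformly Hölder along unstable leaves. Induction on the number of factors gives multiple mixing with the stated rate.

Let $\mathcal Q_0$ be the partition into unstable plaques of a finite partition into small cubes, and put $\mathcal Q=\bigvee_{j\ge0}f^j\mathcal Q_0$. Then $f\mathcal Q$ is coarser than $\mathcal Q$. The atom $\mathcal Q(x)$ contains the unstable ball of radius $t$ around $x$, except on a set of measure $\sum_jO(te^{-cj})=O(t)$.

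Let $\psi$ be Hölder with mean zero. The function $\Psi=\mathbb E(\psi\mid f^{2n}\mathcal Q)$ is bounded, and it satisfies $S_n\Psi=\Psi$ off a set of measure $O(e^{-cn})$. Therefore
$$\|\Psi\|^2=\langle\psi,\Psi\rangle=\langle S_n\psi,\Psi\rangle+O(e^{-cn})=O(e^{-cn^b}).$$
Also $\|\psi-\mathbb E(\psi\mid f^{-n}\mathcal Q)\|=O(e^{-cn})$.

Both $\|\mathbb E(\psi\mid f^{n}\mathcal Q)\|$ and $\|\psi-\mathbb E(\psi\mid f^{-n}\mathcal Q)\|$ are thus summable. By Gordin's theorem [Go], $\psi$ is the sum of a martingale difference and an $L^2$ coboundary. Since $f$ is ergodic, the martingale central limit theorem and invariance principle apply. $\square$
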